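\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\hD}{\widehat D}

\title{Uniqueness of Five-Dimensional Charged Rotating Black Holes\\
without Axial Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a uniqueness theorem for smooth, stationary, asymptotically flat,
non-extremal black holes in $5$-dimensional $U(1)^3$ supergravity, which
contains minimal supergravity, Kaluza-Klein theory and vacuum gravity.
Such a black hole defines seven flux classes in the second cohomology of its
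exterior. We show that a black hole with spin exterior is a Cveti\v{c}-Youm
solution if and only if these classes vanish. Axial symmetry, analyticity,
connectedness of the horizon and its spherical topology are all conclusions of
the theorem.
\end{abstract}

\section{Introduction}

Since the discovery of the black ring \cite{ER}, it has been clear that a
uniqueness theorem in $5$ dimensions needs some topological input. The known
theorems for rotating black holes also need extra symmetry. Morisawa and Ida
\cite{MI} characterized the Myers-Perry solution \cite{MP} among vacuum black
holes with spherical horizon and isometry group $\R\times U(1)^2$. Hollands and
Yazadjiev \cite{HY} treated other topologies, with the same group, by means of
the interval structure. These are Theorems~5.1 and~5.2 of the review by Ida,
Ishibashi and Shiromizu \cite{IIS}. They were extended to minimal supergravity
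by Tomizawa, Yasui and Ishibashi \cite{TYI}, and to toroidally reduced
$11$-dimensional supergravity by Hollands \cite{Hol}. All of these proofs use a
sigma model on a $2$-dimensional orbit space, and so require two axial Killing
fields. The rigidity theorem \cite{HIW,MoI} supplies only one, and it assumes
analyticity.

In $4$ dimensions, both assumptions have recently been removed. Radu \cite{Radu}
introduced a singular limit of the Harrison transformation into the rigidity
problem. Huang, Li, Li and Zhu \cite{HLLZ1,HLLZ2} developed this into a proof of
Kerr uniqueness for smooth black holes, using an area comparison in the first
paper and the positive mass theorem in the second.

Here we prove a theorem of this kind for $5$-dimensional black holes with three
independent charges. The topological input is a necessary and sufficient
condition: certain closed $2$-forms must be exact. One of them is the obstruction
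met by Elvang and Emparan \cite{EE} when they added three charges to the black
ring.

We take from Refs.~\cite{Radu,HLLZ1,HLLZ2} the idea of proving rigidity after a
singular Harrison transformation. The area comparison in
section~\ref{sec:ineq} is adapted from Ref.~\cite{HLLZ1}. Related maps to
$AdS_2\times S^3$ have been used to generate solutions \cite{CHP}. Our proof
departs from these works in two ways. We realize the transformations as boosts
in $6$ dimensions and control their causal structure by the null splitting
theorem, so that no maximal slice is needed. We then obtain rigidity by showing
that the limit spacetime is maximally supersymmetric.

The assumptions and the theorem are stated in the next section.
Section~\ref{sec:tools} sets up the boosts and a lemma on causal structure.
Section~\ref{sec:limit} studies the infinite boost, and
section~\ref{sec:unique} completes the proof. Section~\ref{sec:summary} is a
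summary.

\medskip
\noindent{\em Notations and Conventions}

\smallskip
The signature is $(-+\cdots+)$. The triple $(I,J,K)$ is always a cyclic
permutation of $(1,2,3)$, and sums over $I$ are written explicitly. The interior
of a manifold $P$ is $P^\circ$. A subset of $\R\times P$ lies {\sl over}
$U\subset P$ if it projects into $U$. Causal curves are future directed unless
stated otherwise.

\section{Stationary black holes and their fluxes}

\subsection{Assumptions}

The fields of $U(1)^3$ supergravity are a metric $g$, three closed $2$-forms
$F^I$ and three positive scalars with $X^1X^2X^3=1$. The Lagrangian is
\[
R*1-\frac12\sum_I (X^I)^{-2}\bigl(dX^I\wedge *dX^I+F^I\wedge *F^I\bigr)
\]
plus the Chern-Simons term for which the Maxwell equations read
\begin{equation}
d\bigl[(X^I)^{-2}*F^I\bigr]+F^J\wedge F^K=0 . \label{maxwell}
\end{equation}
The null energy condition holds. Changing the sign of one $F^I$ together with the
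orientation is a symmetry, which we call a {\sl reflection}. Minimal supergravity
is the case $X^I=1$, $F^1=F^2=F^3$. Kaluza-Klein theory is the case $X^1=X^2$,
$F^1=F^2=0$.

Let the fields be invariant under $T=\partial_t$. Put $u=-g(T,T)$, and define
electric potentials by $d\Phi_I=-\iota_TF^I$. Where $u=f^2>0$ we write
\begin{equation}
\begin{gathered}
g=-f^2(dt+\omega)^2+f^{-1}h,\qquad F^I=d\bigl[\Phi_I(dt+\omega)+a^I\bigr],\\
s_I=fX^I,\qquad z_I^\pm=\Phi_I\pm s_I .
\end{gathered}\label{quot}
\end{equation}
By a {\sl regular black hole} we mean a time-oriented solution with the following
properties.

\begin{itemize}
\item[(A1)] $M=\R\times\Sigma$, where $\Sigma$ is a simply connected
$4$-manifold with compact non-empty boundary $S$. It is the union of a compact
set and an end $\{r\ge r_0\}\subset\R^4$. The fields are smooth up to
$H=\R\times S$.

\item[(A2)] Over the end $T$ is future timelike, and for some constants $q_I^\pm$
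\[
h_{ij}=\delta_{ij}+O(r^{-3}),\qquad
z_I^\pm=\pm\bigl(1-q_I^\pm r^{-2}\bigr)+O(r^{-3}).
\]
The components of $\omega$ and $a^I$ are smooth homogeneous functions of degree
$-3$, up to $O(r^{-4})$. The error terms may be differentiated three times.

\item[(A3)] There are no closed timelike curves. Every point of $M^\circ$ lies on
a timelike curve that starts and finishes over the end.

\item[(A4)] $H$ has a $T$-invariant defining function $\rho\ge0$ such that
$\ell=\nabla\rho$ is future null on $H$ and, for an invariant function
$\kappa>0$,
\[
g(\ell,\ell)=2\kappa\rho+O(\rho^2),\qquad \Box\rho=2\kappa+O(\rho).
\]

\item[(A5)] $M^\circ$ has a second completion, with the same end, which satisfies
(A1)--(A4) after $T$ and the time orientation are reversed.
\end{itemize}

Simple connectedness is the usual consequence of topological censorship
\cite{FSW}. Condition (A2) is the asymptotic form used in Ref.~\cite{IIS},
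extended to the matter fields. Condition (A4) says that $H$ is a future horizon
with $\nabla_\ell\ell=\kappa\ell$ and zero expansion. It holds at a
non-degenerate Killing horizon, with $\rho$ the Gaussian null coordinate.
Condition (A5) supplies the past horizon, which is present whenever the horizon
is bifurcate. Nothing is assumed about the ergoregion.

\subsection{Statement of the theorem}

Define $2$-forms on $M$ by
\begin{equation}
\cC_I=-(X^I)^{-2}\iota_T*F^I,\qquad \cD=\iota_T*dT^\flat ,
\end{equation}
\begin{equation}
G_I=\cC_I-\Phi_JF^K-\Phi_KF^J,\qquad
W=\cD-\sum_I\Phi_I\cC_I+\sum_I\Phi_J\Phi_KF^I .
\end{equation}
Equation \eqref{maxwell} gives $d\cC_I=d\Phi_J\wedge F^K+d\Phi_K\wedge F^J$, and
the Einstein equation gives $d\cD=\sum_I d\Phi_I\wedge\cC_I$. Hence $G_I$ and $W$
are closed. We call $[F^I],[G_I],[W]\in H^2(\Sigma;\R)$ the {\sl flux classes}.

\medskip
\noindent{\bf Theorem 2.1:}
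{\em Consider a regular black hole of $U(1)^3$ supergravity with $\Sigma$ spin.
Its exterior $M^\circ$ is the domain of outer communication of a non-extremal
Cveti\v{c}-Youm black hole \cite{CY} if and only if the seven flux classes
vanish.}

\medskip
The Cveti\v{c}-Youm exterior has $H^2=0$, so only sufficiency needs proof. By
Lefschetz duality $H_2(\Sigma;\mathbb Z)$ is torsion free. If $b_2(\Sigma)=0$,
then $\Sigma$ is therefore spin and there is no flux.

\medskip
\noindent{\bf Corollary 2.2:}
{\em A regular black hole with $b_2(\Sigma)=0$ is a Cveti\v{c}-Youm black hole.
In minimal supergravity it is the equal-charge member of that family. In
Kaluza-Klein theory it is the reduction of a boosted Myers-Perry string.}

\subsection{Outline of proof}

Each gauge field can be made into the Kaluza-Klein vector of a $6$-dimensional
solution, which can then be boosted. Vanishing flux allows the three boosts to be
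performed globally. We show that they create neither singularities nor closed
timelike curves, up to and including the speed of light. The limit spacetime
$M_*$ is asymptotic to the near-horizon geometry of the supersymmetric BMPV black
hole \cite{BMPV}, and Witten's boundary integral vanishes there. The future
horizon then yields two Killing spinors and the past horizon two more, so $M_*$
is locally that near-horizon geometry. This determines the topology of $\Sigma$,
produces two axial Killing fields, and shows that the original solution is a
boost of a vacuum one. The theorem of Morisawa and Ida identifies the latter.

\section{Basic tools}\label{sec:tools}

\subsection{Boosts}\label{sec:boost}

Suppose $[F^3]=0$. Choose a $T$-invariant potential $A^3$ with $A^3(T)=\Phi_3$,
and put $\theta=dy+A^3$. The standard lift to $6$ dimensions is
\begin{equation}
g_6=(X^3)^{1/2}g+(X^3)^{-3/2}\theta^2,\qquad
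\cG=F^1\wedge\theta+(X^2)^{-2}*F^2,\qquad e^{2\phi}=X^2/X^1. \label{lift}
\end{equation}
It solves the equations of gravity coupled to a dilaton $\phi$ and a closed
$3$-form $\cG$, and obeys the null energy condition. The dual $3$-form is
obtained by exchanging the indices $1$ and $2$. Conversely, a solution of this
theory reduces along a spacelike symmetry to a solution of $U(1)^3$ supergravity.

Put $t'=t-cy$. If $\xi=\partial_y+cT$ is spacelike, reduction along $\xi$ gives a
new solution on $\R_{t'}\times\Sigma$, with $T=\partial_{t'}$. We call it the
{\sl boost} with index $3$ and parameter $c$. Boosts with indices $1$ and $2$ are
defined in the same way. The construction does not involve the sign of $u$. It
has the following properties.

\smallskip\noindent
{\sl (i) Scalars.} We have $g_6(\xi,\xi)=(X^3)^{-3/2}\Lambda_3(c)$, where
\begin{equation}
\Lambda_I(c)=(1+c\Phi_I)^2-c^2u(X^I)^2 .
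\end{equation}
Since $F'^1=\iota_\xi\cG$, we have $\iota_TF'^1=\iota_TF^1$. So we keep $\Phi_1$,
and likewise $\Phi_2$, unchanged; we set $\Phi_3'=A'^3(T)$. The dilaton is
unchanged, and so is the Gram determinant $-uX^1X^2$ of the two Killing fields.
Hence $\Lambda_1$ and $\Lambda_2$ are unchanged.

\smallskip\noindent
{\sl (ii) Causal curves and the horizon.} Timelike curves lift horizontally to
timelike curves, and project to timelike curves. So the second part of (A3) is
preserved. On functions on $\Sigma$, the inverse metric and $\Box$ are multiplied
by a common positive factor in each lift or reduction. So (A4) is preserved.

\smallskip\noindent
{\sl (iii) Fluxes.} From \eqref{lift},
\begin{equation}
F'^1=F^1+c\,\iota_T\cG,\qquad
\iota_T\cG=-d\Phi_1\wedge\theta+\Phi_3F^1-\cC_2=-G_2-d(\Phi_1\theta), \label{F1}
\end{equation}
and similarly with $1\leftrightarrow2$. Next, the form
$\iota_T\iota_{\partial_y}*_6d\zeta^\flat$ is linear in the Killing field
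$\zeta$. Up to a common sign, it equals $-\cC_3$ for $\zeta=\partial_y$ and
$\cD-\Phi_3\cC_3$ for $\zeta=T$. Thus $\cC_3'=(1+c\Phi_3)\cC_3-c\cD$, and with
\eqref{F1} this gives
\begin{equation}
G_3'=G_3-cW+c\,d(\Phi_1\Phi_2\theta). \label{G3}
\end{equation}
The form $F'^3$ is exact. The last equality in \eqref{F1} holds in both
reductions, so $[G_1]$ and $[G_2]$ are unchanged. Applying \eqref{G3} to the
inverse boost shows that $[W]$ is unchanged. Therefore the vanishing of all flux
classes is preserved.

\smallskip\noindent
{\sl (iv) The region $u>0$.} With $e_t=dt+\omega$ and $e_y=dy+a^3$,
\[
g_6=\frac{\sqrt{s_1s_2}}{s_3}\,(e_y+z_3^+e_t)(e_y+z_3^-e_t)
+\frac{h}{\sqrt{s_1s_2}} .
\]
Hence $h$, $a^3$, $z_1^\pm$ and $z_2^\pm$ are unchanged, and
\begin{equation}
\omega'=\omega-ca^3,\qquad z_3'^\pm=\frac{z_3^\pm}{1+cz_3^\pm},\qquad
s_3'=\frac{s_3}{\Lambda_3(c)},\qquad \Lambda_3(c)=(1+cz_3^+)(1+cz_3^-).
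\label{moebius}
\end{equation}
Let $\cB^I=da^I+\Phi_Id\omega$. Orient $h$ so that $\iota_T*\beta=-f*_h\beta$ for
$2$-forms $\beta$ on the base. Then $\cC_I=(s_Js_K/s_I)*_h\cB^I$ and
$\cD=f^3*_hd\omega$. For $w\in\R^3$ define
\begin{equation}
Y(w)=\prod_I(w_I-\Phi_I)\,d\omega+\sum_I(w_J-\Phi_J)(w_K-\Phi_K)\cB^I
+\sum_I(w_I-\Phi_I)\cC_I+\cD .
\end{equation}
For signs $e_I=\pm1$ with product $e$, its value at $w_I=z_I^{e_I}$ is
\begin{equation}
Y^{e_1e_2e_3}=f^3(*_h+e)\Bigl(d\omega+\sum_Ie_I\cB^I/s_I\Bigr). \label{chiral}
\end{equation}
This is self-dual for $e=1$ and anti-self-dual for $e=-1$. The boost acts by
\begin{equation}
Y'\Bigl(w_1,w_2,\frac{w_3}{1+cw_3}\Bigr)=\frac{Y(w)}{1+cw_3}. \label{Yrule}
\end{equation}
To see this, note that both sides are affine in each new variable and have the
stated duality at the eight points $z'^{\pm}$. Such a family is determined by its
coefficients $d\omega'$ and $\cB'^I$. These agree on the two sides, by
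\eqref{moebius} and by $\cB'^1=(1+c\Phi_3)\cB^1-c\,\cC_2$ (and
$1\leftrightarrow2$), which follows from \eqref{F1}.

\smallskip
For $|c|<1$ one may instead use Lorentz-transformed coordinates in the
$(t,y)$-plane. We call the result a {\sl Lorentz boost}. It differs from the boost
above only by constant rescalings and a constant shift of $\Phi_3$, which mix the
flux classes linearly. It acts by $z_3\mapsto(z_3+c)/(1+cz_3)$ and preserves
(A2), with
\begin{equation}
q_3^\pm\mapsto\Bigl(\frac{1-c}{1+c}\Bigr)^{\pm1}q_3^\pm . \label{qboost}
\end{equation}
The non-extremal Cveti\v{c}-Youm black holes are those obtained from non-extremal
Myers-Perry black holes by one Lorentz boost for each index.

\subsection{A lemma on causal structure}

We shall use Galloway's null splitting theorem in the following form
(Ref.~\cite{Gal}, Theorem~IV.1, with the completeness hypothesis that its proof
uses). Let the null energy condition hold, and let $\eta$ be a null line, that
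is, an inextendible achronal null geodesic. Suppose the generators of
$\partial I^-(\eta)$ are future complete and those of $\partial I^+(\eta)$ are
past complete. Then the components of these two boundaries containing $\eta$
coincide, and form a smooth closed achronal null hypersurface.

Consider a spacetime $\R_\sigma\times P$ of any dimension with Killing field
$T=\partial_\sigma$. Here $P$ is connected, has compact non-empty boundary, and
has one connected end $\{r\ge r_0\}$, with $r$ proper. Write $\Delta\sigma$ for
the change of $\sigma$ along a curve, and $g_\perp$ for the metric orthogonal
to $T$.

\medskip
\noindent{\bf Lemma 3.1:}
{\em Assume the null energy condition, (A3) and (A4). Assume that over the end
$T$ is future timelike and $u\,g_\perp$ is complete at infinity. Then:

(a) Along each integral curve of $\ell$ on $H$, $\sigma$ grows at least linearly.

(b) There are no closed causal curves.

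(c) Suppose also that $d\sigma$ is timelike over the end, and that one of the
following holds as $R\to\infty$:
\begin{itemize}
\item[(c1)] $\Delta\sigma\to\infty$ uniformly for causal curves over the end
which run between $r=r_0$ and $r=R$, in either direction;
\item[(c2)] any two points of $\{r=R\}$ are joined by the projection of a
timelike curve with $\Delta\sigma=o(1)$, uniformly.
\end{itemize}
Then $d(\sigma-v)$ is timelike everywhere, including on $H$, for some compactly
supported $v\in C^\infty(P)$.}

\medskip
The use of null lines to rule out a time advance goes back to Ref.~\cite{PSW}.
Step~2 below modifies Lemma~8.5.5 of Ref.~\cite{HE}, and the recurrence argument
in Step~4 is as in Ref.~\cite{Min}.

\medskip
\noindent{\sl Proof.}
Choose an invariant future timelike field $N$ with $g(N,\ell)=-1$ on $H$.
Parametrize causal curves by $g(N,\dot\gamma)=-1$, and call the parameter $s$
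length. We scale $N$ over the end so that curves escaping to infinity have
infinite length. Locally uniform limits of such curves are again of this kind.
By (A4), $\dot\rho\le C\rho$ near $H$. So a causal curve which meets $H$ can
continue only as a generator, and one starting in the interior cannot reach $H$
towards the past.

Fix a point $o$ in the end. By (A3), each point of $P^\circ$ can be joined to
$o$, and $o$ to it, by projections of timelike curves with locally bounded
$\Delta\sigma$. Since $T$ is timelike over $o$, the absence of closed timelike
curves gives
\begin{equation}
\Delta\sigma\ge-C_U\quad\text{for causal curves with both endpoints over }U,
\label{lower}
\end{equation}
for each compact $U\subset P^\circ$.

Let $\gamma$ be a null geodesic over a compact set, with
$\nabla_{\dot\gamma}\dot\gamma=k\dot\gamma$. Then
$2k=(\mathcal L_Ng)(\dot\gamma,\dot\gamma)$, so $k$ is bounded. Move $\gamma(s)$
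by the flow of $N$ for a small time $b(s)$. The new curve satisfies
\begin{equation}
g(\dot\gamma_b,\dot\gamma_b)=2(kb-\dot b)+O(b^2+\dot b^2). \label{push}
\end{equation}

{\sl Step 1: the horizon.} For a generator, $k=\kappa$. With $b=-\varepsilon$ a
small constant, $\gamma_b$ is uniformly timelike and lies over a compact subset
of $P^\circ$. It remains timelike if $\gamma_b(s)$ is translated by $-\delta s$
along $T$, for small $\delta>0$. Then \eqref{lower} gives
$\Delta\sigma\ge\delta s-C$ along generators, which is (a).

By compactness, there is a collar of $\partial P$ over which all causal curves of
some fixed length have $\Delta\sigma\ge1$. Cut an arbitrary causal curve at its
first and last points outside this collar. We see that \eqref{lower} holds for
all compact $U\subset P$.

{\sl Step 2: no null geodesic $\gamma:\R\to\R\times P$ with $g(T,\dot\gamma)=0$
lies in a compact set.} Suppose one does. Its closure misses $H$, since otherwise
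a limit curve would contradict (a). Let $\lambda$ be the affine parameter with
$\lambda(0)=0$ and $\dot\lambda(0)=1$, so that $\ddot\lambda=k\dot\lambda$. For
$s\ge0$ put
\[
x=\frac{\dot\lambda}{1+\lambda},\quad b=-\varepsilon x
\quad\text{if }\lambda(\infty)=\infty;\qquad
x=\frac{\dot\lambda}{\lambda(\infty)-\lambda},\quad b=\varepsilon x
\quad\text{otherwise}.
\]
Then $\dot x=kx\mp x^2$ respectively. In both cases $0<x\le1+\sup|k|$ and
$\int_0^\infty x\,ds=\infty$. By \eqref{push},
\[
g(\dot\gamma_b,\dot\gamma_b)=-2\varepsilon x^2+O(\varepsilon^2x^2),\qquad
g(\dot\gamma_b,T)=O(\varepsilon x).
\]
So $\dot\gamma_b-\varepsilon xT$ is timelike for small $\varepsilon$. Translating
$\gamma_b(s)$ by $-\varepsilon\int_0^sx$ gives a timelike curve over a compact set
on which $\sigma\to-\infty$. This contradicts \eqref{lower}.

{\sl Step 3: null lines.} Call a causal curve $\eta:\R\to\R\times P^\circ$
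{\sl tame} if, over each compact subset of $P$, $\sigma$ is bounded above on
$I^-(\eta)$ and below on $I^+(\eta)$. We claim that no tame curve is achronal.

Suppose $\eta$ is one; it is then a null line. From each point of
$\overline{I^-(\eta)}$ there issues a limit curve of infinite length inside that
set. By (a), the set therefore misses $H$.

Suppose a generator $\gamma$ of $\partial I^-(\eta)$ is future incomplete. Over
the end, an affinely parametrized null geodesic has constant speed with respect
to $u\,g_\perp$. So $\gamma$ stays over a compact set, and by tameness and
\eqref{lower} it stays in a compact set. Incompleteness and the bound on $k$ give
$\dot\lambda\to0$, hence $g(T,\dot\gamma)\to0$. A limit of the curves
$\gamma(n+\cdot)$ contradicts Step~2. In the same way, the generators of
$\partial I^+(\eta)$ are past complete.

The splitting theorem now gives a hypersurface
$\cN\subset\partial I^+(\eta)\cap\partial I^-(\eta)$. By tameness its projection
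to $P$ is proper. The projection misses $\partial P$, so its degree mod $2$ is
zero. Over the end, a $T$-orbit meets $\cN$ at most once, and transversally.
Hence it does not meet $\cN$ at all, and $\cN$ is compact. By (A3), some timelike
curve from the end to the end passes through $\cN$, and by achronality it does so
exactly once. Close it up over the end. The loop has odd intersection number with
$\cN$, yet a $T$-translate of it is disjoint from $\cN$. This proves the claim.

{\sl Step 4: no causal curve defined on $\R$ lies in a compact set.} The curves
lying in a given compact set form a compact, shift-invariant family. If it is not
empty, it contains a recurrent curve $\eta$. This curve misses $H$ by (a), and is
tame by \eqref{lower}. By Step~3, $\eta(s_1)\ll\eta(s_2)$ for some $s_1,s_2$. By
recurrence, $\eta(s_3)\ll\eta(s_2)$ for some $s_3>s_2$, and we obtain a closed
timelike curve. This proves the assertion, and (b) with it.

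Together with \eqref{lower}, it also shows the following. Over any compact set,
all causal curves of some fixed length $L$ have $\Delta\sigma\ge2$.

{\sl Step 5: positive delay.} From now on assume the hypotheses of (c). Then
$\sigma$ increases along causal curves over the end, so \eqref{lower} holds with
one constant for all causal curves. We claim that there are $R>r_0$ and
$\delta>0$ such that
\begin{equation}
\Delta\sigma\ge\delta\quad
\text{for causal curves with endpoints over $\{r\ge R\}$ which pass over }
\{r\le r_0\}. \label{delay}
\end{equation}
Under (c1) this is immediate. Under (c2), suppose it fails. After truncation we
have curves $\gamma_n$ with endpoints over $\{r=n\}$ and $\Delta\sigma\le1/n$.
We may take $\gamma_n(0)$ over $\{r\le r_0\}$, with $\sigma=0$ there. A limit
curve $\eta$ has bounded $\sigma$, so it misses $H$ and is tame. By Step~3 it has
two timelike related points. Thus for large $n$ we can modify $\gamma_n$, keeping
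its projected endpoints, so as to lower $\Delta\sigma$ by a fixed amount. Closing
it up by (c2) and then along $T$ gives a closed timelike curve.

{\sl Step 6: the time function.} Over $U=\{r\le R+2\}$, widen the cones by
putting $g_\varepsilon=g-\varepsilon N^\flat\otimes N^\flat$. For small
$\varepsilon$, compactness and Steps~4 and~5 give two facts about
$g_\varepsilon$-causal curves over $U$. Those of length $L$ have
$\Delta\sigma\ge1$. Those with both endpoints over $\{r\ge R\}$ have
$\Delta\sigma\ge0$.

Let $v_0(x)$ be the infimum of $\Delta\sigma$ over $g_\varepsilon$-timelike
curves over $U$ running from $\{r\ge R\}$ to $x$. It is locally bounded and upper
semicontinuous on $P^\circ$, and vanishes for $r\ge R$. The function
$\sigma-v_0$ does not decrease along $g_\varepsilon$-timelike curves.

Choose a smooth finite-dimensional family of maps $\varphi_\alpha:P\to P^\circ$,
$C^1$-close to the identity and equal to it for $r\ge R+1$. Arrange that
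$\alpha\mapsto\varphi_\alpha(x)$ is a submersion when $r(x)\le R+\frac12$. Let $v$
be the average of $v_0\circ\varphi_\alpha$ against a smooth compactly supported
probability density. Then $v$ is smooth and compactly supported, and $\sigma-v$
does not decrease along $g_{\varepsilon/2}$-causal curves over $U$. Its
differential is non-zero, and hence timelike for $g$. \hfill$\square$

\section{The infinite boost}\label{sec:limit}

In this section we fix a regular black hole with vanishing flux classes and
$\Sigma$ spin.

\subsection{Global existence}

We perform the three boosts in succession. By section~\ref{sec:boost}(iii), the
required potential exists at each stage. Since $H^1(S^3)=0$, we can choose $t$
and the potentials so that, far out in the end, $\omega$ and $a^I$ are the
decaying radial-gauge primitives of their exterior derivatives. We extend the
potentials inwards by a fixed continuous linear rule. The fields then depend
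continuously on the boost parameters, in $C^\infty$ on compact sets.

\medskip
\noindent{\bf Proposition 4.1:}
{\em For every $(c_1,c_2,c_3)\in[0,1]^3$, the boosted solution is smooth and
satisfies (A3) and (A4). If all $c_I<1$, then $d(t-v)$ is timelike in it for some
compactly supported $v$.}

\medskip
\noindent{\sl Proof.}
Consider one boost, the preceding ones having parameters less than $1$. Use
coordinates $\sigma=t-cy$ and $y$, and identify $y$ modulo $1$ at fixed $\sigma$.
This gives a continuous family of metrics on $\R_\sigma\times P$, where
$P=S^1\times\Sigma$ and the circles are the orbits of $\xi$. Apart from the
absence of closed timelike curves, the basic hypotheses of Lemma~3.1 hold for
$c\in[0,1]$. For $c<1$, $d\sigma$ is timelike near infinity and (c1) holds.

Let $E\subset[0,1]$ be the set of $c$ for which there is no closed timelike
curve. It contains $0$, since for $c=0$ such a curve would project to one in $5$
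dimensions. It is closed, since closed timelike curves survive small
perturbations. It is open in $[0,1)$, since the time function of Lemma~3.1(c)
remains one for nearby $c$. So $E=[0,1]$.

By Lemma~3.1(b), $\xi$ is spacelike for all $c\in[0,1]$. For $c<1$, the average
of the time function over $S^1$ descends to $5$ dimensions.

Applying this to the original solution with each index in turn, we obtain
$\Lambda_I(c)>0$ on $\Sigma$ for $c\in[0,1]$. As $\Lambda_I$ is unaffected by the
other two boosts, the composite is smooth on the closed cube. The absence of
closed timelike curves extends to the closed cube by continuity.
\hfill$\square$

\medskip
Reflections give the same result for negative parameters. The construction also
applies to the past completion in (A5). Its potentials differ from ours on
$M^\circ$ by shifts $y\mapsto y+\chi(x)$, so it gives the same boosted interior.
In particular, Lorentz boosts preserve all our hypotheses.

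Let $M_*$ be the solution with $c_1=c_2=c_3=1$, and mark its fields with a star.

\subsection{An inequality for the charges}\label{sec:ineq}

Put $Q_I=2q_I^-$. Then $\Lambda_I(1)=Q_Ir^{-2}+O(r^{-3})$, so $Q_I\ge0$. By
\eqref{Yrule},
\[
d\omega_*=-Y(-1,-1,-1)=-Y^{---}+O(r^{-6}).
\]
The leading term is a closed anti-self-dual form on $\R^4\setminus\{0\}$ with
components of degree $-4$. Inversion turns it into a closed self-dual form with
bounded, harmonic, and hence constant components. After an orthogonal change of
coordinates we therefore have, for some constant $J$,
\begin{equation}
\omega_*=\frac{J\varsigma}{r^2}+O(r^{-4}),\qquad
\varsigma=\frac{x^1dx^2-x^2dx^1+x^3dx^4-x^4dx^3}{r^2}.
\end{equation}

\medskip
\noindent{\bf Proposition 4.2:} {\em $Q_1Q_2Q_3>J^2$.}

\medskip
\noindent{\sl Proof.}
Let $g_c$ be the metric with all three parameters equal to $c$. Write its volume
form at $H$ as $d\rho\wedge dt\wedge\mu$. By (A4), the form
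$\iota_\ell(dt\wedge\mu)$ is closed on $H$, so the projected flow of $\ell$
preserves $\mu$. On spacelike cross-sections this closed form is the area form.
The horizon area is thus
\[
A(c)=\int_S dt(\ell)\,|\mu| .
\]
The integral is continuous up to $c=1$. By Lemma~3.1(a) applied to $M_*$, the
long-time averages of $dt(\ell)$ are positive. Hence $A(1)>0$.

Now put $\varepsilon=1-c$, $x=(2\varepsilon)^{-1/2}\hat x$ and
$t=2\varepsilon\hat t$. By \eqref{moebius} and \eqref{Yrule}, as $c\to1$ the
metrics $g_c$ converge in $C^1$, uniformly on each region $\hat r\ge\delta>0$, to
the BMPV metric
\[
-Z^{-2/3}\bigl(d\hat t+J\varsigma/\hat r^2\bigr)^2+Z^{1/3}d\hat x^2,\qquad
Z=\prod_I\bigl(1+Q_I/\hat r^2\bigr).
\]
Take any $\delta>0$ with $\prod_I(\delta^2+Q_I)>J^2$. In this metric, the sets
$\Omega=\{t=t_0,\ \hat r\ge\delta\}$ are spacelike. The spheres in them are
homogeneous, with area
\[
a(\hat r)=2\pi^2\Bigl[\prod_I(\hat r^2+Q_I)-J^2\Bigr]^{1/2}.
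\]
Since $a'>0$, the past-directed inward null normal of $\partial\Omega$ has
negative expansion. For $c$ near $1$, $\Omega$ is spacelike and this expansion is
negative in $g_c$ as well.

Fix such a $c$, and let $\Sigma_0=\{t=v\}$ be the slice of Proposition~4.1. Causal
curves have bounded speed with respect to $t-v$, so $J^-(\Omega)$ is closed. It
misses $H$. Given a thin collar of $\partial\Sigma_0$, (A3) shows that for large
$t_0$ the rest of $\Sigma_0$ lies in $I^-(\Omega)$. Then
$B=\partial J^-(\Omega)\cap\Sigma_0$ lies in the collar and projects onto
$\partial\Sigma_0$. Its area is at least $A(c)-o(1)$ as the collar shrinks.

Each point of $B$ is reached from $\partial\Omega$ along a past inward normal null
geodesic with no earlier focal point. By the Raychaudhuri equation, the area of
$B$ is at most that of $\partial\Omega$. Shrinking the collar, and then letting
$c\to1$, we get
\[
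0<A(1)\le a(\delta).
\]
If $Q_1Q_2Q_3\le J^2$, we could choose $\delta$ so that $a(\delta)$ is arbitrarily
small. \hfill$\square$

\medskip
In particular $q_I^->0$, and by reflection $q_I^+>0$. Equations \eqref{moebius}
and \eqref{Yrule} now give
\begin{equation}
s_{*I}=\frac{r^2}{Q_I}\bigl(1+O(r^{-1})\bigr),\qquad
z^+_{*I}=\frac12+O(r^{-2}),\qquad
Y_*^{e_1e_2e_3}=O(r^{2n-4}), \label{asym}
\end{equation}
where $n$ is the number of minus signs.

Use the orthonormal coframe consisting of $e^0=f(dt+\omega)$ and $f^{-1/2}$ times
an asymptotically Cartesian $h$-orthonormal coframe. In it, the connection,
$d\log X^I$ and $F^I/X^I$ are linear in
\begin{equation}
f^{1/2}\partial h,\qquad f^{1/2}dz_I^\pm/s_I,\qquad f^{-1}Y^{e_1e_2e_3}.
\label{frame}
\end{equation}
By \eqref{asym}, these quantities for $M_*$ converge as $r\to\infty$ to those of
the {\sl model solution}
\begin{equation}
h=\delta,\qquad s_I=r^2/Q_I,\qquad\omega=J\varsigma/r^2,\qquad
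F^I=-d[s_I(dt+\omega)] . \label{model}
\end{equation}
This is the BMPV near-horizon geometry. It is invariant under
$(t,x)\mapsto(\lambda^{-2}t,\lambda x)$. By Proposition~4.2, its slices of
constant $t$ are spacelike cylinders. Hence $dt$ is timelike near infinity in
$M_*$, and (c2) holds with $\Delta t=O(R^{-2})$.

By Lemma~3.1(c), $M_*$ has spacelike slices $t=v(x)$, with boundary on $H$ and
with $v$ constant near infinity. We call these slices {\sl admissible}.

\subsection{Killing spinors}

We use four-component spinors, with $\{\gamma_a,\gamma_b\}=2g_{ab}$. Put
$\bar F=\frac13\sum_IF^I/X^I$ and
\begin{equation}
\begin{aligned}
\hn_a&=\nabla_a-\frac i8\bigl(\gamma_a{}^{bc}-4\delta_a^b\gamma^c\bigr)\bar F_{bc},\\
\lambda_I&=\gamma^a\partial_a\log X^I
+\frac i2\bigl(F^I_{ab}/X^I-\bar F_{ab}\bigr)\gamma^{ab}.
\end{aligned}
\end{equation}
A Killing spinor satisfies $\hn\psi=0$ and $\lambda_I\psi=0$. The Clifford
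representation that matches the sign in \eqref{maxwell} is the one in which
self-dual forms of $h$ annihilate the spinors with $i\gamma^0\eta=\eta$. We need
the following standard facts \cite{GGHPR,GR,BW}.

\begin{itemize}
\item[(K1)] Charge conjugation is antilinear, has square $-1$, and commutes with
$i\gamma_a$. It preserves the Killing spinor equations.

\item[(K2)] For a Killing spinor, $V^a=-\psi^\dagger\gamma^0\gamma^a\psi$ is a
symmetry of the solution, and $-g(V,V)$ is the square of a smooth real function.

\item[(K3)] Suppose that $h=\delta$, that $dz_I^+=0$, and that $Y^{e_1e_2e_3}=0$
for $n\le1$. By \eqref{chiral} this says that $F^I=-d[s_I(dt+\omega)]+\Theta^I$,
with $\Theta^I$ self-dual and $(1+*_h)d\omega=\sum_I\Theta^I/s_I$. Then
$f^{1/2}\eta$ solves the Killing spinor equations for every constant
$\eta=i\gamma^0\eta$. The verification is pointwise linear algebra in the
quantities \eqref{frame}.
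\end{itemize}

On a spacelike slice, use the Hermitian product defined by the unit normal. Let
$i,j$ be tangential indices, and put $\hD=\gamma^i\hn_i$. The Witten-Nester
identity is
\begin{equation}
\sum_i|\hn_i\psi|^2+\frac18\sum_I|\lambda_I\psi|^2-|\hD\psi|^2
=\operatorname{div}U,\qquad
U^i=-\operatorname{Re}\langle\psi,\gamma^{ij}\hn_j\psi\rangle . \label{WN}
\end{equation}
For minimal supergravity this is the identity of Ref.~\cite{GKLTT}. For general
$\bar F$, that computation leaves additional terms proportional to the Einstein
constraints, Gauss law and Bianchi identity of the minimal theory. The
constraints of the $U(1)^3$ theory turn them into
$\frac18\sum_I|\lambda_I\psi|^2$. Equivalently, \eqref{WN} is the $T^6$ reduction
of the identity of $11$-dimensional supergravity; see Ref.~\cite{Hull} for the
general argument.

At $H$ we impose the usual elliptic chirality condition \cite{GHHP},
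\begin{equation}
\ell^a\gamma_a\psi=0 . \label{bc}
\end{equation}
It makes $V=\varphi\ell$ for some function $\varphi$. The flux of $U$ through the
boundary is then, up to sign,
$\operatorname{Re}\psi^\dagger\gamma^0\gamma^A\hn_A\psi$, with $A$ tangent to the
boundary. The $\bar F$ terms in this expression are imaginary. What remains is
half of $\varphi$ times the expansion of $\ell$, which vanishes.

\medskip
\noindent{\bf Lemma 4.3:}
{\em On each admissible slice of $M_*$ there is a non-zero spinor satisfying
$\hn_i\psi=0$, $\lambda_I\psi=0$ and \eqref{bc}.}

\medskip
\noindent{\sl Proof.}
We first show that $\hD:H^1\to L^2$, with condition \eqref{bc}, is Fredholm of
index zero.

Along a radial ray in the model \eqref{model}, scale invariance gives
$\hn_{r\partial_r}=r\partial_r-\mathbb A$, with $\mathbb A$ a constant traceless
matrix. By (K3), $\mathbb A$ has the double eigenvalue $1$. By (K1), its other two
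eigenvalues are complex conjugates, so they have real part $-1$. A Fourier
transform in $\log r$ gives
$\|\psi\|_{L^2}\le C\|\hn_{r\partial_r}\psi\|_{L^2}$ for compactly supported
$\psi$. With \eqref{WN}, this gives $\|\psi\|_{H^1}\le C\|\hD\psi\|_{L^2}$ on the
model cylinder.

Consequently, for any data on $\Sigma$ which converge to a model with
$J^2<Q_1Q_2Q_3$, elliptic estimates give
\[
\|\psi\|_{H^1}\le C\bigl(\|\hD\psi\|_{L^2}+\|\psi\|_{L^2(\{r\le R\})}\bigr)
\]
for some $R$. This step does not use the constraints. So $\hD$ is semi-Fredholm,
and its index is constant under deformations of such data. Deform our data to
agree with the model near infinity, and then let $J$ go to $0$. The end is now
static and purely electric, and the electric term of $\hD$ is anti-Hermitian. So
$\hD$ is skew-adjoint up to a compactly supported term of order zero, and its
index is zero.

If $\hD$ has a non-zero kernel, integrating \eqref{WN} proves the lemma.
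Otherwise $\hD$ is onto. Let $\psi_0$ be supported in the end and equal to
$f_*^{1/2}\eta$ for large $r$, with $\eta\ne0$ as in (K3). Then
$|\psi_0|\sim r$. By (A2) and \eqref{asym}, those quantities \eqref{frame} which
vanish in (K3) are $O(r^{-3})$ in $M_*$. Hence
\[
|\hn\psi_0|+\sum_I|\lambda_I\psi_0|=O(r^{-2}).
\]
The volume element of the end is comparable to $r^{-1}dr\,d\Omega_3$. So these
quantities lie in $L^2$, and the flux of $U$ for $\psi_0$ through the sphere of
radius $r$ is $O(r^{-1})$.

It follows that the left side of \eqref{WN} integrates to zero for
$\psi=\psi_0+\chi$, whenever $\chi$ is compactly supported and obeys \eqref{bc}.
By density, the same holds for all $\chi\in H^1$ obeying \eqref{bc}. Choose
$\chi$ with $\hD\chi=-\hD\psi_0$. Then $\psi$ solves the required equations, and
$\psi\ne0$ because $\psi_0\notin L^2$. \hfill$\square$

\medskip
\noindent{\bf Proposition 4.4:}
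{\em $M_*^\circ$ has four linearly independent Killing spinors.}

\medskip
\noindent{\sl Proof.}
On an admissible slice, the solutions in Lemma~4.3 form a space of even complex
dimension, by (K1). This space injects into the $2$-dimensional kernel of
$\ell^a\gamma_a$ at any boundary point. So its dimension is $2$. Its values at a
point $p$ form the plane obtained by $\hn$-transport of that kernel from $H$ to
$p$, along any curve in the slice.

The $T$-translates of one slice foliate $M_*$, and so define a smooth rank-$2$
bundle $\cS$ annihilated by the $\lambda_I$. Let $\Sigma'$ be a small deformation
of a leaf near an interior point, and let $p\in\Sigma'$ be near that point. Join
$p$ to $H$ by one curve in $\Sigma'$ and by another in the leaf through $p$.
Choose them so that their projections meet only at the initial point, with
independent tangents there. If the deformation is small, a third admissible slice
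contains both curves. So the plane which $\Sigma'$ defines at $p$ is $\cS_p$.

Thus $\cS$ is parallel and flat along all these deformed slices. Their tangent
vectors span $TM$, and their tangent $2$-planes span $\Lambda^2TM$. So $\cS$ is
parallel and flat. Since $M$ is simply connected, we obtain a $2$-dimensional,
$T$-invariant space $\cK_+$ of Killing spinors obeying \eqref{bc} on $H$. The
same argument at the past horizon gives a second such space $\cK_-$ on
$M_*^\circ$.

Let $\psi\in\cK_+$. On $H$ the field $V=\varphi\ell$ is null, so by (K2)
$g(V,V)$ vanishes there to second order. Therefore
$\nabla_VV=-\frac12\nabla g(V,V)=0$ on $H$, that is,
$\ell(\varphi)=-\kappa\varphi$. Along a generator, then, $\psi\to0$ in any
invariant norm, while $t\to+\infty$ by Lemma~3.1(a). The norms on $\cK_+$ given
by evaluation at points of $\{0\}\times S$ are uniformly equivalent. Hence the
eigenvalues of $\mathcal L_T$ on $\cK_+$ have negative real part. By time
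reversal, those on $\cK_-$ have positive real part. So $\cK_+\cap\cK_-=0$.
\hfill$\square$

\section{Uniqueness}\label{sec:unique}

We now prove Theorem~2.1. Since all $q_I^\pm$ are positive, \eqref{qboost} shows
that three Lorentz boosts will arrange
\begin{equation}
q_I^+=q_I^-\qquad(I=1,2,3). \label{neutral}
\end{equation}
It suffices to show that a solution satisfying \eqref{neutral} is a non-extremal
Myers-Perry black hole.

\subsection{Local geometry of the limit}

By Proposition~4.4, the matrices $\lambda_I$ vanish on $M_*$. Thus
\begin{equation}
X_*^I=\text{const},\qquad F^I_*/X_*^I=\bar F . \label{minimal}
\end{equation}
The symmetries in (K2) span every tangent space, so $(g_*,\bar F)$ is locally
homogeneous, and hence analytic. The connection $\hn$ is flat. The $\gamma^a$ and
$\gamma^{ab}$ parts of this condition express $\nabla\bar F$ and the Riemann
tensor as universal quadratic expressions in $\bar F$. So the local geometry is
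determined by the Lorentz conjugacy class of $\bar F$ at one point.

The eigenvalues of $\bar F$ are constant, and so equal those of the model
\eqref{model}. As $J^2<Q_1Q_2Q_3$, they include a non-zero real pair, and in that
case they determine the conjugacy class. Hence $M_*^\circ$ is locally isomorphic
to the model.

The maximal extension $\mathscr B$ of the model is described in
Ref.~\cite{GMT}. It is a simply connected, geodesically complete, homogeneous
$S^3$-bundle over the universal cover of $AdS_2$. The projection is a
semi-Riemannian submersion with spacelike fibres. Its horizontal plane $\Pi$ is
spanned by the two null eigenvectors of $\bar F$. The symmetry algebra is
\begin{equation}
\mathfrak{sl}(2,\R)\oplus\mathfrak{su}(2)\oplus\mathfrak u(1)\quad(J\ne0),
\qquad \mathfrak{sl}(2,\R)\oplus\mathfrak{so}(4)\quad(J=0). \label{algebra}
\end{equation}
By simple connectedness, there is a developing map $M_*^\circ\to\mathscr B$.

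\subsection{Topology}

The field $T$ projects to a Killing field $\bar T$ of $AdS_2$. Let
$\nu=-g_*(T^\Pi,T^\Pi)$, where $T^\Pi$ is the component of $T$ in $\Pi$. It is a
function on $\Sigma$, and is the pull-back of $-|\bar T|^2$. Since $\nu\ge u_*$,
it tends to infinity in the end.

On $H$, the Raychaudhuri equation gives $|\iota_\ell\bar F|^2=0$. So $\ell$ is a
null eigenvector of $\bar F$, and lies in $\Pi$. As $T$ is orthogonal to $\ell$,
we get $\nu=0$ on $S$.

The end of $M_*$ maps into one component $\mathscr W$ of the region where
$\bar T$ is timelike. This component is all of $AdS_2$, a Poincar\'e wedge or a
Rindler wedge, and in each case it is causally convex. Timelike curves project to
timelike curves, so (A3) shows that all of $M_*^\circ$ maps into $\mathscr W$.
In the first case $-|\bar T|^2$ has a positive lower bound, which contradicts
$\nu|_S=0$. In the other two cases it has no critical point in $\mathscr W$.

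Therefore $\nu:\Sigma^\circ\to(0,\infty)$ is a proper submersion. Its fibre is a
closed simply connected $3$-manifold. So $\Sigma^\circ\cong S^3\times\R$, and the
horizon is a single $3$-sphere.

\subsection{Reduction to the vacuum case}

By \eqref{minimal} and \eqref{asym}, $X_*^I$ is proportional to $1/Q_I$. So in
the end, $Q_Is_{*I}$ and $Q_I\,d\Phi_{*I}$ are independent of $I$. Since
$z_{*I}^+\to\frac12$, so are
\begin{equation}
Q_I\Bigl(\frac12-z_{*I}^\pm\Bigr)=q_I^-\,\frac{1-z_I^\pm}{1+z_I^\pm}.
\label{cross}
\end{equation}
The leading term for the upper sign shows that $q_I^+q_I^-$ is independent of
$I$. By \eqref{neutral}, all the $q_I^\pm$ are then equal, and \eqref{cross}
gives $z_1^\pm=z_2^\pm=z_3^\pm$.

Now \eqref{minimal} makes $Y_*(w)$ symmetric in $w_1,w_2,w_3$. By \eqref{Yrule},
so is $Y(w)$. In the end we thus have
\[
X^I=1,\qquad\Phi_1=\Phi_2=\Phi_3,\qquad\cB^1=\cB^2=\cB^3 ,
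\]
and hence $F^1=F^2=F^3$. The same conclusion holds for the reflected solution
with $F^1$ replaced by $-F^1$. So $F^I=0$ in the end.

The original solution is recovered from the analytic solution $M_*^\circ$ by three
lifts and reductions. Locally these can be performed with analytic potentials, so
the original solution is locally analytic. Hence $F^I=0$ and $X^I=1$ everywhere,
and $g$ is a vacuum metric.

\subsection{Axial symmetries and completion of the proof}

Each element of the algebra \eqref{algebra} lies in a $3$-dimensional Abelian
subalgebra. So $M_*^\circ$ has two further symmetries $\zeta_1,\zeta_2$ which
commute with each other and with $T$. The functions $\zeta_k(\Phi_{*I})$ are
constant. They vanish, because $\zeta_k$ is tangent to the level sets of $u_*$,
which are compact in the end of $\Sigma$.

For an invariant potential $A$ with $A(T)=\Phi$, write
$\mathcal L_{\zeta_k}A=-d\chi_k$. Then $T(\chi_k)=0$. So
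$\zeta_k+\chi_k\partial_y$ is a symmetry of the lift which commutes with $T$ and
$\partial_y$. It descends through the inverse boost, and preserves the new
electric potentials. After three steps we obtain Killing fields of $g$, still
denoted $\zeta_k$. They commute with $T$, and their projections to
$\Sigma^\circ$ are independent and commute.

These fields extend smoothly to $H$ by Killing transport. Differentiating
$g(\ell,\ell)=2\kappa\rho+O(\rho^2)$ along $\zeta_k$ gives
\[
\ell(\zeta_k\rho)=\kappa\,\zeta_k\rho\quad\text{on }H .
\]
Evaluating at the maximum and the minimum of $\zeta_k\rho$ on $S$ shows that
$\zeta_k\rho=0$ there. The $\zeta_k$ are also tangent to the level sets of $u$,
which near infinity project to $3$-spheres. So they are complete.

Their projections act by isometries on such a sphere, and remain independent on
it, since a Killing field of $h$ vanishing on a hypersurface is zero. A torus
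acting effectively on $S^3$ has dimension at most $2$. Hence the projections
generate a $2$-torus. The commutator $[\zeta_1,\zeta_2]$ is a constant multiple of
$T$. The constant equals $d\omega(\zeta_1,\zeta_2)$, which vanishes on a
degenerate orbit of the torus. An element of the flow which acts trivially on the
sphere preserves $h$ and $dt+\omega$, and so is a time translation. After
subtracting multiples of $T$ from the $\zeta_k$, we therefore have an isometric
action of $\R\times U(1)^2$.

Finally, write the mass and angular momenta of $g$ as $3\pi m/8G$ and
$\pi m a_k/4G$, $k=1,2$. Then $Q_I=m$, and $|J|=m|a_1\pm a_2|$, where the sign
depends on the orientation. Proposition~4.2, applied with both orientations,
gives
\begin{equation}
m>(|a_1|+|a_2|)^2 . \label{subextremal}
\end{equation}
The theorem of Morisawa and Ida (Ref.~\cite{MI}; Theorem~5.1 of Ref.~\cite{IIS})
concerns asymptotically flat vacuum black holes with isometry group
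$\R\times U(1)^2$, a single non-degenerate horizon $S^3$, spatial exterior
$S^3\times\R$, and charges obeying \eqref{subextremal}. It states that such a
black hole is the Myers-Perry solution with the same mass and angular momenta. We
have established all these properties, and Lemma~3.1(c) supplies a Cauchy slice.
Undoing the three Lorentz boosts completes the proof of Theorem~2.1.
\hfill$\square$

\section{Summary}\label{sec:summary}

We have characterized the non-extremal Cveti\v{c}-Youm family among all smooth
regular black holes of $U(1)^3$ supergravity with spin exterior. The two axial
symmetries and the spherical horizon assumed in Refs.~\cite{MI,TYI} are replaced
by the vanishing of seven cohomology classes, a condition which is also
necessary.

Every other regular black hole with spin exterior must carry flux through some
$2$-cycle. This applies to rings, lenses, the prism horizons discussed in
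Ref.~\cite{IIS}, configurations with several horizons, and solutions with fewer
than two axial symmetries. In vacuum the only available flux is the twist
$\iota_T*dT^\flat$, so it must have a non-zero period, whatever the topology of
the exterior. In the charged theories, the flux condition cannot be replaced by
spherical horizon topology, as the capped black hole of Ref.~\cite{ST} shows.

The theorem does not classify the solutions with flux, and it does not cover
degenerate horizons or non-spin exteriors. Non-degeneracy was used in
Lemma~3.1(a), in separating $\cK_+$ from $\cK_-$, and in extending the axial
symmetries to the horizon. The spin condition was used only to construct the
Killing spinors.

\begin{thebibliography}{99}
\bibitem{ER} R.~Emparan and H.~S.~Reall, Phys.\ Rev.\ Lett.\ {\bf 88} (2002), 101101.
\bibitem{MI} Y.~Morisawa and D.~Ida, Phys.\ Rev.\ D {\bf 69} (2004), 124005.
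\bibitem{MP} R.~C.~Myers and M.~J.~Perry, Ann.\ of Phys.\ {\bf 172} (1986), 304.
\bibitem{HY} S.~Hollands and S.~Yazadjiev, Commun.\ Math.\ Phys.\ {\bf 283} (2008), 749.
\bibitem{IIS} D.~Ida, A.~Ishibashi and T.~Shiromizu, {\em Topology and uniqueness
of higher dimensional black holes}, arXiv:1105.3491.
\bibitem{TYI} S.~Tomizawa, Y.~Yasui and A.~Ishibashi, Phys.\ Rev.\ D {\bf 79}
(2009), 124023, arXiv:0901.4724.
\bibitem{Hol} S.~Hollands, Class.\ Quantum Grav.\ {\bf 29} (2012), 205009.
\bibitem{HIW} S.~Hollands, A.~Ishibashi and R.~M.~Wald, Commun.\ Math.\ Phys.\
{\bf 271} (2007), 699.
\bibitem{MoI} V.~Moncrief and J.~Isenberg, Class.\ Quantum Grav.\ {\bf 25} (2008), 195015.
\bibitem{Radu} A.~F.~Radu, {\em Rigidity of stationary black holes with small ADM
angular momentum}, arXiv:2610.09729.
\bibitem{HLLZ1} Y.~Huang, J.~Li, J.~Li and X.-P.~Zhu, {\em The uniqueness of
smooth stationary black holes}, arXiv:2611.16853.
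\bibitem{HLLZ2} Y.~Huang, J.~Li, J.~Li and X.-P.~Zhu, {\em Nonexistence of smooth
stationary vacuum multi-black-hole configurations}, arXiv:2612.44998.
\bibitem{EE} H.~Elvang and R.~Emparan, J.\ High Energy Phys.\ {\bf 11} (2003), 035.
\bibitem{CHP} S.~Chakraborty, P.~Heidmann and G.~Patashuri, {\em Generating
rotation in a snap}, arXiv:2605.15258.
\bibitem{FSW} J.~L.~Friedman, K.~Schleich and D.~M.~Witt, Phys.\ Rev.\ Lett.\
{\bf 71} (1993), 1486.
\bibitem{CY} M.~Cveti\v{c} and D.~Youm, Nucl.\ Phys.\ B {\bf 476} (1996), 118.
\bibitem{BMPV} J.~C.~Breckenridge, R.~C.~Myers, A.~W.~Peet and C.~Vafa, Phys.\
Lett.\ B {\bf 391} (1997), 93.
\bibitem{Gal} G.~J.~Galloway, {\em Maximum principles for null hypersurfaces and
null splitting theorems}, Ann.\ Henri Poincar\'e {\bf 1} (2000), 543.
\bibitem{PSW} R.~Penrose, R.~D.~Sorkin and E.~Woolgar, gr-qc/9301015.
\bibitem{HE} S.~W.~Hawking and G.~F.~R.~Ellis, {\em The Large Scale Structure of
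Space-Time} (Cambridge University Press, 1973).
\bibitem{Min} E.~Minguzzi, J.\ Math.\ Phys.\ {\bf 49} (2008), 062503.
\bibitem{GGHPR} J.~P.~Gauntlett, J.~B.~Gutowski, C.~M.~Hull, S.~Pakis and
H.~S.~Reall, Class.\ Quantum Grav.\ {\bf 20} (2003), 4587.
\bibitem{GR} J.~B.~Gutowski and H.~S.~Reall, J.\ High Energy Phys.\ {\bf 04} (2004), 048.
\bibitem{BW} I.~Bena and N.~P.~Warner, Adv.\ Theor.\ Math.\ Phys.\ {\bf 9} (2005), 667.
\bibitem{GKLTT} G.~W.~Gibbons, D.~Kastor, L.~A.~J.~London, P.~K.~Townsend and
J.~Traschen, Nucl.\ Phys.\ B {\bf 416} (1994), 850.
\bibitem{Hull} C.~M.~Hull, Commun.\ Math.\ Phys.\ {\bf 90} (1983), 545.
\bibitem{GHHP} G.~W.~Gibbons, S.~W.~Hawking, G.~T.~Horowitz and M.~J.~Perry,
Commun.\ Math.\ Phys.\ {\bf 88} (1983), 295.
\bibitem{GMT} J.~P.~Gauntlett, R.~C.~Myers and P.~K.~Townsend, Class.\ Quantum
Grav.\ {\bf 16} (1999), 1.
\bibitem{ST} R.~Suzuki and S.~Tomizawa, {\em A capped black hole in five
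dimensions}, Phys.\ Rev.\ D {\bf 109} (2024), L121503.
\end{thebibliography}

\end{document}
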